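\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\meas{\operatorname{meas}}
\newtheorem{teo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{oss}{Remark}

\begin{document}

\title{Smooth KAM tori are never isolated}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
In 2015 Eliasson, Fayad and Krikorian \cite{EFK} proved that a KAM torus of a real--analytic Hamiltonian is always accumulated by other KAM tori, and asked for a $C^\infty$ example in which this fails. We show that there is none. A KAM torus of a $C^\infty$ Hamiltonian is either accumulated by a positive measure set of KAM tori, or belongs to a smooth one--parameter family of tori with the same frequency. Similar alternatives hold inside the energy level and for symplectic maps. In three or more degrees of freedom the result is optimal: we construct systems in which every orbit outside one such family escapes.
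\end{abstract}

\tableofcontents

\section{Introduction}

Let $H$ be a $C^\infty$ function on a symplectic manifold of dimension $2d$, with $d\ge2$. A {\sl KAM torus} of $H$ is an invariant $C^\infty$ Lagrangian torus on which the flow is $C^\infty$--conjugate to a linear flow $\theta\mapsto\theta+\omega t$ with Diophantine frequency. This means that $\omega$ belongs, for some $\gamma,\tau>0$, to
$$D(\gamma,\tau):=\big\{\nu\in\R^d:\ |k\cdot\nu|\ge\gamma|k|^{-\tau}\ \ \forall\,k\in\Z^d\smallsetminus\{0\}\big\}\,.$$
By Weinstein's neighborhood theorem, near such a torus there are symplectic coordinates $(\theta,r)\in\T^d\times\R^d$, $\T=\R/2\pi\Z$, in which the torus is $\{r=0\}$ and, up to a constant,
\begin{equation}\label{H}
H(\theta,r)=\omega\cdot r+O(|r|^2)\,,\qquad \dot\theta=\partial_rH\,,\quad \dot r=-\partial_\theta H\,.
\end{equation}
Under a nondegeneracy condition on the higher order terms, KAM theory produces many more tori near $\{r=0\}$. The problem studied here is whether one KAM torus forces the existence of others when no such condition is imposed.

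For analytic systems M.~Herman \cite{herman} conjectured that the nearby tori fill a set of positive measure, and the following was proved in \cite{EFK}.

\begin{teo}[\bf Eliasson, Fayad, Krikorian]\label{tEFK}
If $H$ in {\rm(\ref{H})} is real--analytic and $\omega$ is Diophantine, then $\{r=0\}$ is accumulated by analytic KAM tori.
\end{teo}

The same paper contains, for $d\ge4$, smooth Hamiltonians for which the nearby tori have measure zero. In those examples a hyperplane of actions is still foliated by KAM tori, and the authors pose the following problem \cite[\S2.4]{EFK}.

\medskip\noindent
{\bf Problem:} ``{\sl It would be interesting to construct smooth examples with an isolated KAM-torus, thus showing that the phenomenon of {\rm[Theorem \ref{tEFK}]} is purely analytic.}''

\medskip
We prove that such examples do not exist, in any dimension.

\begin{teo}\label{main}
Let $\mathcal T$ be a KAM torus, with frequency $\omega$, of a $C^\infty$ Hamiltonian. Then at least one of the following holds.
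\begin{itemize}
\item[\rm(a)] Every neighborhood of $\mathcal T$ contains a union of KAM tori of positive measure.
\item[\rm(b)] $\mathcal T$ lies in a $C^\infty$ submanifold of dimension $d+1$, without boundary, foliated by KAM tori with frequency $\omega$.
\end{itemize}
In particular, $\mathcal T$ is accumulated by other KAM tori.
\end{teo}

The accumulation already takes place at fixed energy.

\begin{teo}\label{iso}
Let $\mathcal T$ be as above and let $\mathcal E$ be its energy level. Then at least one of the following holds.
\begin{itemize}
\item[\rm(a)] Every neighborhood of $\mathcal T$ in $\mathcal E$ contains a union of KAM tori of positive $(2d-1)$--dimensional measure.
\item[\rm(b)] $\mathcal T$ lies in a $C^\infty$ submanifold of $\mathcal E$ of dimension $d+1$, without boundary, foliated by KAM tori with frequencies proportional to $\omega$.
\end{itemize}
\end{teo}

For a symplectic diffeomorphism in dimension $2n$, a KAM torus is an invariant $C^\infty$ Lagrangian torus on which the map is $C^\infty$--conjugate to $\theta\mapsto\theta+2\pi\alpha$, with $(\alpha,1)$ Diophantine.

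\begin{cor}\label{maps}
A KAM torus of a $C^\infty$ symplectic diffeomorphism is either accumulated by a positive measure set of KAM tori, or belongs to a smooth one--parameter family of KAM tori with the same $\alpha$.
\end{cor}

The one--parameter families in these statements may be the only invariant objects near $\mathcal T$.

\begin{teo}\label{example}
Let $d\ge3$ and $\omega\in\R^d\smallsetminus\{0\}$. There exist a line $\ell\subset\omega^\perp$ through the origin, a neighborhood $\mathcal U$ of $\T^d\times\{0\}$, and a $C^\infty$ Hamiltonian $H$ defined near $\overline{\mathcal U}$, such that:
\begin{itemize}
\item[\rm(i)] $H-\omega\cdot r$ vanishes to infinite order on $\T^d\times\ell$;
\item[\rm(ii)] every orbit starting in $\mathcal U\smallsetminus(\T^d\times\ell)$ leaves $\mathcal U$, both in the future and in the past.
\end{itemize}
\end{teo}

\begin{oss}\label{oss1}
{\small Some comments on these results and on their relation to earlier work follow.
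\begin{itemize}
\item[(i)] Two smooth cases were known. One is that of a Birkhoff normal form which is nondegenerate in the sense of R\"ussmann \cite{russmann}; see \cite{EFK}. The other is $d=2$, by Herman's last geometric theorem \cite{FK,EFK}. In the degenerate analytic case, \cite{EFK} obtains a family of tori from a direction along which the Birkhoff normal form is constant; a short proof is given in the recent note \cite{isochronous}. That step needs analyticity. Indeed, in Theorem~\ref{example} the Birkhoff normal form is linear, and yet only one line of tori survives. Our proof makes no use of this normal form.

\item[(ii)] Our construction resembles the method applied by Chierchia and Pusateri \cite{CP} to the planetary problem. They remove a degeneracy by adding a degree of freedom whose action enters as a coefficient of the old actions. They also exploit the fact that nondegeneracy of the size of a power of the small parameter is enough, provided the obstacles are of higher order. We add $d$ new actions $\xi$ and consider $H+\xi\cdot r$; this is the extended phase space form of the counterterms of Moser \cite{moser} and Herman \cite{fejoz}, also used in \cite{EFK}.

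In \cite{CP,fejoz} one returns to the original system because the added term commutes with $H$. Here it does not commute. We use instead that the extended system has a smooth normal form $K(c,\xi)$. Its restriction $N=K(\cdot,0)$ gives a frequency map for $H$ which is a {\sl gradient}, even inside the resonant gaps (Proposition~\ref{nf}). Related constructions are P\"oschel's integrability on Cantor sets \cite{poschel} and the potential for non--twist tori of Gonz\'alez, Haro and de la Llave \cite{GHL}.

\item[(iii)] The main new ingredient is Theorem~\ref{grad}. A gradient map is either constant on a segment through a given point, or it covers balls of radius a fixed power of $\eta$ within distance $\eta$ of its value at that point, for arbitrarily small $\eta$. Such balls cannot fit into the resonant gaps near a Diophantine vector. Theorem~\ref{grad} is a quantitative form of the classical ruling of gradient maps with zero Jacobian, due to Hartman and Nirenberg \cite{HN}.

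\item[(iv)] Theorem~\ref{example} uses the conjugation method of Anosov and Katok \cite{AK}, as do the examples in \cite{EFK}. It lowers their dimension from $d\ge4$ to $d\ge3$ and replaces their hyperplane by a line. For elliptic equilibria there is no analogue of Theorem~\ref{main}: Fayad and Saprykina \cite{FS} constructed, for $d\ge4$ and any frequency, smooth Hamiltonians with no invariant torus of dimension $d$. There the actions range only over an orthant, which a line through the origin need not enter.

\item[(v)] We do not address the analytic conjecture of Herman (for elliptic fixed points, see the preprint \cite{yuan}). Nor do we determine the least finite differentiability under which Theorem~\ref{main} remains true.
\end{itemize}}
\end{oss}

\section{Twisted conjugacy and degenerate gradient maps}

We recall in \S\ref{sH} the only result of KAM theory that we need. The dichotomy for gradient maps is stated in \S\ref{sG} and proved in \S\ref{sP}.

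\subsection{Herman's theorem}\label{sH}

The following conventions are used throughout.
\begin{itemize}
\item $|\cdot|$ is the euclidean norm or the associated operator norm. The letters $C$ and $\kappa$ denote large and small positive constants, which may change from line to line.
\item For a function $F$ on $\R^n$, $\sigma_1(x)\ge\dots\ge\sigma_n(x)$ are the absolute values of the eigenvalues of the Hessian $F''(x)$.
\item By the {\sl inverse function theorem} we mean its quantitative form. Suppose a map has bounded $C^2$ norm and the inverse of its differential at $x$ has norm $O(1/\lambda)$, with $\lambda$ small. Then the map is a diffeomorphism on a ball of radius $\kappa\lambda$ about $x$, and the image contains a ball of radius $\kappa'\lambda^2$ about the image of $x$.
\end{itemize}

The resonant gaps near a Diophantine vector can be made as thin as we wish by increasing the exponent.

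\begin{lem}\label{gaps}
Let $\omega\in D(\gamma,\tau_0)$, $p\ge1$ and $\tau=d+p(\tau_0+1)$. Let $\Pi$ be either $\R^d$ or the hyperplane $\{\nu_d=\omega_d\}$. Then, for small $\eta$,
$$\meas_\Pi\big\{\nu\in\Pi\smallsetminus D(\gamma/2,\tau):\ |\nu-\omega|<\eta\big\}\le C\eta^p\,.$$
\end{lem}

\begin{proof}
Let $\nu\in\Pi$ satisfy $|\nu-\omega|<\eta$ and $|k\cdot\nu|<\frac\gamma2|k|^{-\tau}$. Then
$$\eta|k|\ge|k\cdot(\nu-\omega)|>\tfrac\gamma2|k|^{-\tau_0}\,.$$
Hence $|k|>M:=(\gamma/2\eta)^{1/(\tau_0+1)}$, and the component of $k$ parallel to $\Pi$ is a nonzero integer vector. For each such $k$, the points $\nu$ in question lie in a slab of $\Pi$ of width at most $\gamma|k|^{-\tau}$. Summing over $|k|>M$ gives the bound $CM^{d-\tau}\le C\eta^p$.
\end{proof}

The next statement is the Lagrangian case of Herman's twisted conjugacy theorem in the $C^\infty$ class, with Whitney--smooth dependence on the frequency. Its proof is in F\'ejoz \cite[\S\S2--5]{fejoz}.

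\begin{teo}[\bf Herman]\label{tHerman}
Let $H$ be a $C^\infty$ Hamiltonian as in {\rm(\ref{H})}, with $\omega\in D(\gamma,\tau)$. There exist a neighborhood $V$ of $(0,\omega)$ in $\R^d\times\R^d$ and $C^\infty$ maps $\beta:V\to\R^d$ and $u:\T^d\times V\to\R$, with
\begin{equation}\label{czero}
\beta(0,\nu)=\nu-\omega\,,\qquad u(\theta,0,\nu)=0\,,
\end{equation}
such that the following holds. If $(c,\nu)\in V$ and $\nu\in D(\gamma,\tau)$, then the graph
$$r=c+\partial_\theta u(\theta,c,\nu)$$
is invariant for the Hamiltonian $H+\beta(c,\nu)\cdot r$. The flow on it is conjugate to the linear flow with frequency $\nu$, by a $C^\infty$ diffeomorphism isotopic to the identity.
\end{teo}

\begin{oss}
In \cite{fejoz} every Hamiltonian close to one of the form $\nu\cdot r+O(|r|^2)$ is written, in a locally unique way, as a normal form with frequency $\nu$, composed with a fibered exact symplectic map, plus a counterterm linear in $r$. The data depend smoothly on the Hamiltonian and Whitney--smoothly on $\nu$. Theorem~\ref{tHerman} is this result for the family $H(\theta,c+r)+(\nu-\omega)\cdot r$, followed by a Whitney extension in $\nu$, with $u$ of zero mean. For Diophantine $\nu$, (\ref{czero}) follows from local uniqueness. For the other $\nu$ it is arranged by subtracting $u(\theta,0,\nu)$ from $u$ and $\beta(0,\nu)-\nu+\omega$ from $\beta$.
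\end{oss}

\subsection{A dichotomy for gradient maps}\label{sG}

\begin{teo}\label{grad}
Let $F$ be a $C^5$ function near $0\in\R^n$ with $\nabla F(0)=0$, and let $a=60^{\,n-1}$. Then at least one of the following holds.
\begin{itemize}
\item[\rm(A)] There are $\kappa>0$, positive numbers $\eta_i\to0$ and balls $B_i$ converging to the origin, such that $\nabla F$ is a diffeomorphism on $B_i$ and $\nabla F(B_i)$ contains a ball of radius $\kappa\eta_i^{2a}$ contained in $\{|\nu|<2\eta_i\}$.
\item[\rm(B)] $\nabla F$ vanishes on a nontrivial segment centered at the origin.
\end{itemize}
\end{teo}

\begin{oss}
The exponent depends on $n$ only. This matters, because it must be known before the Diophantine class in Theorem~\ref{tHerman} is chosen. The gradient structure is essential: for $n\ge2$ the map $x\mapsto(|x|^2,0,\dots,0)$ satisfies neither alternative.
\end{oss}

\subsection{Proof of Theorem \ref{grad}}\label{sP}

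The proof has two preliminary steps:
\begin{itemize}
\item[\bf1] where $F''$ has approximately rank $j$, a partial Legendre transform of $F$ is almost affine in the remaining $n-j$ variables;
\item[\bf2] this property persists up to a fixed distance, and yields a disc on which $\nabla F$ is almost constant.
\end{itemize}
In both steps $1\le j<n$ and $F$ is $C^5$ on $\{|x|\le3\rho\}$. We split $\R^n$ orthogonally into variables $y\in\R^j$ and $z\in\R^{n-j}$, and write $W:=F_{yy}^{-1}$. The constants do not depend on the splitting, nor on the small parameters $\lambda$ and $\eta$.

\subsubsection{Step 1: The partial Legendre transform}

Where $W$ exists, $(\xi,z):=(F_y,z)$ are local coordinates. The function $L(\xi,z):=\xi\cdot y-F(y,z)$ satisfies
\begin{equation}\label{leg}
L_\xi=y\,,\quad L_z=-F_z\,,\quad L_{\xi\xi}=W\,,\quad L_{zz}=-S\,,
\end{equation}
where $S:=F_{zz}-F_{zy}WF_{yz}$ is the Schur complement of $F_{yy}$ in $F''$.

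\begin{lem}\label{schur}
Let $\lambda$ be small and $|\bar x|\le2\rho$. Assume that $|W(\bar x)|\le1/\lambda$, and that $\sigma_{j+1}\le C\lambda^{20}$ on the ball of radius $\lambda$ about $\bar x$. Regard $S$ as a function of $(\xi,z)$. Then, at the point corresponding to $\bar x$,
$$|S|+|\partial_\xi S|+|\partial_\xi^2S|\le C\lambda\,.$$
\end{lem}

\begin{proof}
By the inverse function theorem, $(\xi,z)$ are coordinates on a ball of radius $\kappa\lambda$ about $\bar x$, on which $|W|\le2/\lambda$. They cover a ball of radius $\kappa'\lambda^2$.

At any point of the first ball, let $A$ be the matrix obtained from $F''$ by replacing its $n-j$ eigenvalues of least modulus with zero. Then $|A-F''|\le C\lambda^{20}$, so that $|A_{yy}^{-1}|\le4/\lambda$. Since $A$ has rank at most $j$, the Schur complement of $A_{yy}$ in $A$ vanishes. Comparing the two Schur complements gives
$$|S|\le C\lambda^{-2}\lambda^{20}=C\lambda^{18}\,.$$

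In the old variables, the derivatives with respect to $\xi$ and $z$ are the operators $W\partial_y$ and $\partial_z-F_{zy}W\partial_y$. Also $\partial W=-W(\partial F_{yy})W$. Thus each derivative raises the degree in the entries of $W$ by at most two. As $S$ has degree one, its third derivatives in $(\xi,z)$ are $O(\lambda^{-7})$.

Consider now the Taylor polynomial of degree two of $S$ at the given point. On the ball of radius $\lambda^8$ it is bounded by $C\lambda^{18}+C\lambda^{-7}\lambda^{24}\le C\lambda^{17}$. Its coefficients of degree one are therefore $O(\lambda^{9})$, and those of degree two are $O(\lambda)$.
\end{proof}

\subsubsection{Step 2: Approximate rulings}

\begin{lem}\label{ruling}
Let $a\ge1$ and assume that
\begin{equation}\label{upper}
\sigma_{j+1}(x)\le|\nabla F(x)|^{60a}\qquad\text{for }|x|\le3\rho\,.
\end{equation}
Let $\eta>0$ be small enough, and let $x_0$ satisfy
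$$|x_0|\le\rho/2\,,\qquad|\nabla F(x_0)|\le\eta\,,\qquad\sigma_j(x_0)\ge\eta^a\,.$$
Then $|\nabla F|\le2\eta$ on a flat $(n-j)$--dimensional disc with center $x_0$ and radius $\rho$.
\end{lem}

\begin{proof}
Put $\lambda:=\eta^{3a}\le\eta^3$. Choose orthonormal coordinates $(y,z)$ centered at $x_0$ which diagonalize $F''(x_0)$, with $y$ corresponding to the $j$ eigenvalues of largest modulus. Then $F_{yz}(x_0)=0$ and $|W(x_0)|\le\lambda^{-1/3}$.

Fix a unit vector $e\in\R^{n-j}$. Let $x(t)=(y(t),te)$ be the curve through $x_0$ along which $F_y$ is constant, that is,
$$y'=-WF_{yz}\,e\,,\qquad y(0)=0\,.$$
Write $W(t):=W(x(t))$. We have $y'(0)=0$, and hence $|W'(0)|\le C|W(0)|^2\le C\lambda^{-2/3}$.

Suppose that the curve exists on $[0,T]$, with $T\le\rho$, and satisfies there
\begin{equation}\label{boot}
|W(t)|\le1/\lambda\,,\qquad|y(t)|\le\rho/2\,,\qquad|\nabla F(x(t))|\le2\eta\,.
\end{equation}
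On the ball of radius $\lambda$ about $x(t)$ we have $|\nabla F|\le3\eta$. By (\ref{upper}), $\sigma_{j+1}\le C\lambda^{20}$ on that ball, so Lemma~\ref{schur} applies at $x(t)$.

In the coordinates $(\xi,z)$ the curve is a straight line with $\xi$ constant. Therefore (\ref{leg}) gives
$$y''=-\partial_\xi(e\cdot Se)\,,\qquad\frac d{dt}F_z(x(t))=Se\,,\qquad W''=-\partial_\xi^2(e\cdot Se)\,.$$
All three right--hand sides are $O(\lambda)$. Integrating from $t=0$ we obtain, on $[0,T]$,
\begin{equation}\label{better}
|W(t)|\le C\lambda^{-2/3}\,,\qquad|y(t)|\le C\lambda\,,\qquad|\nabla F(x(t))|\le\eta+C\lambda\,.
\end{equation}
For small $\eta$ these bounds are strictly better than (\ref{boot}). By continuation, the curve exists and satisfies (\ref{better}) up to $t=\rho$.

The point $(0,te)$ is within $C\lambda$ of $x(t)$, so $|\nabla F(0,te)|\le\eta+C\lambda\le2\eta$. Since $e$ was arbitrary, the lemma follows.
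\end{proof}

\subsubsection{Conclusion of the proof of Theorem \ref{grad}}

For $1\le j\le n$ put $a_j:=60^{\,j-1}$, and consider the property
\begin{quote}
$(P_j)$\quad every neighborhood of $0$ contains a point where $\sigma_j>|\nabla F|^{a_j}$.
\end{quote}
If $(P_j)$ holds, there are points $x_i\to0$ and positive numbers $\eta_i\to0$ with
\begin{equation}\label{seq}
|\nabla F(x_i)|\le\eta_i\,,\qquad\sigma_j(x_i)\ge\eta_i^{a_j}\,.
\end{equation}
Indeed, take $\eta_i=|\nabla F(x_i)|$ if this number is nonzero, and any sufficiently small $\eta_i$ otherwise. There are three cases.

\smallskip\noindent
{\sl $(P_1)$ fails.} Then $|F''|\le|\nabla F|$ near $0$. Gronwall's inequality along rays gives $\nabla F\equiv0$ near $0$, so (B) holds.

\smallskip\noindent
{\sl $(P_j)$ holds and $(P_{j+1})$ fails, for some $j<n$.} Then (\ref{upper}) holds with $a=a_j$ and some $\rho>0$. By (\ref{seq}) and Lemma~\ref{ruling}, for large $i$ we have $|\nabla F|\le2\eta_i$ on an $(n-j)$--dimensional disc with center $x_i$ and radius $\rho$. A subsequence of these discs converges to a disc with center $0$ and radius $\rho$, on which $\nabla F=0$. So (B) holds.

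\smallskip\noindent
{\sl $(P_n)$ holds.} Then $|F''(x_i)^{-1}|\le\eta_i^{-a}$ by (\ref{seq}). The inverse function theorem, applied to $\nabla F$ at $x_i$, gives (A). \hfill$\blacksquare$

\section{Proofs of Theorems \ref{main} and \ref{iso}}

Let $H$ be as in (\ref{H}), with $\omega$ Diophantine. Add $d$ pairs of conjugate variables $(\psi,\xi)\in\T^d\times\R^d$, and consider the extended Hamiltonian
$$\tilde H(\theta,r,\xi):=H(\theta,r)+\xi\cdot r\,.$$
The new actions $\xi$ are integrals, and the original system is recovered at $\xi=0$. However degenerate $H$ may be, the mixed derivative $\partial_\xi\partial_r\tilde H$ is the identity. This leads to the following normal form for $H$.

\begin{pro}\label{nf}
Let $\omega\in D(\gamma,\tau)$. There exist a $C^\infty$ function $N$ near $0\in\R^d$, with $N(0)=0$ and $\nabla N(0)=\omega$, and a $C^\infty$ diffeomorphism $\Psi$ between neighborhoods of $\T^d\times\{0\}$, equal to the identity on $\T^d\times\{0\}$, with the following property. If $c$ is small and $\nabla N(c)\in D(\gamma,\tau)$, then $\Psi(\T^d\times\{c\})$ is a KAM torus of $H$. It is a graph over $\T^d$, with frequency $\nabla N(c)$ and energy $N(c)$.
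\end{pro}

\begin{proof}
Write $D:=D(\gamma,\tau)$. By Lemma~\ref{gaps} with $p=d+1$, there is $\tau'$ such that every point of $D$ is a Lebesgue density point of $D':=D(\gamma/2,\tau')$. Apply Theorem~\ref{tHerman} with the set $D'$.

By (\ref{czero}), the map $(c,\nu)\mapsto(c,\xi):=(c,\beta(c,\nu))$ is a local diffeomorphism sending $(0,\omega)$ to $(0,0)$. Let $\nu(c,\xi)$ be given by its inverse, and set
$$w(\theta,c,\xi):=u\big(\theta,c,\nu(c,\xi)\big)\,,\qquad
K(c,\xi):=\int_{\T^d}\tilde H(\theta,c+\partial_\theta w,\xi)\,\frac{d\theta}{(2\pi)^d}\,.$$
Since $w$ vanishes for $c=0$ and $\partial_\theta w$ has zero mean,
\begin{equation}\label{K}
K(c,\xi)=(\omega+\xi)\cdot c+O(|c|^2)\,.
\end{equation}
In particular, $(c,\xi)\mapsto(c,\partial_cK(c,\xi))$ is injective near $(0,0)$.

We claim that
\begin{equation}\label{freq}
\nu(c,\xi)\in D\quad\Longrightarrow\quad\partial_cK(c,\xi)=\nu(c,\xi)\,.
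\end{equation}
If $\nu(c,\xi)\in D'$, the graph $r=c+\partial_\theta w$ contains a dense orbit of $\tilde H(\cdot,\cdot,\xi)$. Hence $\tilde H$ is constant on it:
\begin{equation}\label{HJ}
\tilde H(\theta,c+\partial_\theta w,\xi)-K(c,\xi)=0\qquad\forall\,\theta\,.
\end{equation}
If $\nu(c,\xi)\in D$, then $(c,\xi)$ is a density point of the set where (\ref{HJ}) holds. The differential of a smooth function vanishes at every density point of its zero set. We may therefore differentiate (\ref{HJ}) with respect to $c_i$ at such a point, and we get
\begin{equation}\label{dHJ}
X_i+X\cdot\partial_\theta(\partial_{c_i}w)=\partial_{c_i}K\,,\qquad X(\theta):=\partial_r\tilde H(\theta,c+\partial_\theta w,\xi)\,.
\end{equation}
The motion on the graph is $\dot\theta=X(\theta)$. Along an orbit, the time average of $X$ is $\nu(c,\xi)$. The second term in (\ref{dHJ}) is the time derivative of a bounded function, so its average is zero. This proves (\ref{freq}).

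Now define
$$N(c):=K(c,0)\,,\qquad\Psi(\theta,c):=\big(\theta,\,c+\partial_\theta w(\theta,c,0)\big)\,.$$
By (\ref{K}), $N(0)=0$ and $\nabla N(0)=\omega$. At $(c,\xi)=(0,0)$, equation (\ref{dHJ}) reads $\omega\cdot\partial_\theta(\partial_{c_i}w)=0$. As $\omega$ is nonresonant, $\partial_\theta\partial_cw(\theta,0,0)=0$. Thus $\Psi$ is a diffeomorphism near $\T^d\times\{0\}$.

Finally, let $c$ be small with $\nu:=\nabla N(c)\in D$, and put $\xi:=\beta(c,\nu)$. Then $\xi$ is small and $\nu(c,\xi)=\nu$. By (\ref{freq}),
$$\partial_cK(c,\xi)=\nu=\partial_cK(c,0)\,,$$
so $\xi=0$ by injectivity. The counterterm vanishes, and $\Psi(\T^d\times\{c\})$ is a KAM torus of $H$ with frequency $\nu$. Its energy is $N(c)$ by (\ref{HJ}).
\end{proof}

For the two theorems, we rescale time so that $\omega_d=1$, and let $\omega\in D(\gamma,\tau_0)$. We fix
$$p:=2d\cdot60^{\,d-1}+1\,,\qquad\tau:=d+p(\tau_0+1)\,,$$
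and take $N$ and $\Psi$ from Proposition~\ref{nf}, applied to the set $D(\gamma/4,\tau)$.

\medskip\noindent
{\bf Proof of Theorem \ref{main}.} Apply Theorem~\ref{grad}, with $n=d$, to $F(c):=N(c)-\omega\cdot c$.

In case (B), $\nabla N=\omega$ on an open segment $J$ centered at $0$. Then $\Psi(\T^d\times J)$ is the submanifold required in (b).

In case (A), $\nabla N(B_i)$ contains a ball of measure at least $\kappa\eta_i^{p-1}$, lying within distance $2\eta_i$ of $\omega$. By Lemma~\ref{gaps}, the part of this ball outside $D(\gamma/2,\tau)$ has measure at most $C\eta_i^p$. Hence, for large $i$, the set
$$A_i:=\{c\in B_i:\ \nabla N(c)\in D(\gamma/2,\tau)\}$$
has positive measure. The sets $\Psi(\T^d\times A_i)$ are unions of KAM tori, have positive measure, and converge to $\mathcal T$. This is (a). \hfill$\blacksquare$

\medskip\noindent
{\bf Proof of Theorem \ref{iso}.} Write $\omega=(\alpha,1)$ and $c=(c',c_d)$. Near the origin, $\{N=0\}$ is a graph
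$$c_d=-\alpha\cdot c'-F(c')\,,\qquad\nabla F(0)=0\,.$$
On this graph,
$$\nabla N=\partial_{c_d}N\cdot\big(\alpha+\nabla F(c'),\,1\big)\,,\qquad\partial_{c_d}N\ge1/2\,.$$
Thus, whenever $(\alpha+\nabla F(c'),1)\in D(\gamma/2,\tau)$, Proposition~\ref{nf} gives a KAM torus in $\{H=0\}$. Apply Theorem~\ref{grad} to $F$, with $n=d-1$.

In case (B), the segment lifts to a smooth curve in $\{N=0\}$ along which $\nabla N$ is proportional to $\omega$. This gives (b).

In case (A), we argue as before, using Lemma~\ref{gaps} with $\Pi=\{\nu_d=1\}$. We obtain sets $A_i\subset\{N=0\}$ of positive $(d-1)$--dimensional measure, converging to $0$, such that $\Psi(\T^d\times A_i)$ consists of KAM tori in $\{H=0\}$. Since $\Psi$ is a diffeomorphism, these unions have positive $(2d-1)$--dimensional measure. This gives (a). \hfill$\blacksquare$

\medskip\noindent
{\bf Proof of Corollary \ref{maps}.} In Weinstein coordinates the map is $T_{2\pi\alpha}\circ g$, where $T_v(\theta,r):=(\theta+v,r)$ and $g(\theta,r)=(\theta+O(|r|),r+O(|r|^2))$. Conjugating $g$ by the dilations $r\mapsto sr$, $0<s\le1$, gives a smooth symplectic isotopy $g_s$ from $g_0=\mathrm{id}$ to $g_1=g$. It fixes $\{r=0\}$ pointwise, so it is generated by a Hamiltonian which is $O(|r|^2)$.

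Let $s(t)$ go from $0$ to $1$ on $[0,2\pi]$ and be constant near the endpoints. Then $T_{t\alpha}\circ g_{s(t)}$ is generated by a Hamiltonian $h(\theta,r,t)=\alpha\cdot r+O(|r|^2)$ which is smooth and $2\pi$--periodic in $t$. Apply Theorem~\ref{iso} to $r_{n+1}+h(\theta,r,\theta_{n+1})$. The resulting tori are graphs, and their last frequency equals $1$. Their sections by $\{\theta_{n+1}=0\}$ are the required tori. \hfill$\blacksquare$

\section{Proof of Theorem \ref{example}}

After permuting coordinates and rescaling time, we may assume $\omega_d=1$. Write
$$r=(x,y,u,z)\in\R\times\R\times\R^{d-3}\times\R\,,\qquad\alpha:=(\omega_1,\omega_2)\,.$$
In the first two steps we work with three degrees of freedom, with actions $(x,y,z)$ and angles $(\theta_1,\theta_2,\theta_d)$, and with a small parameter $\mu\ge0$. At the end $\mu$ will be $|u|^2+H^2$.

\subsection{Step 1: An integrable system with frequencies on a polygon}

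Choose $v_j^0\in\Q^2$, $j\ge1$, with
$$v_j^0-\alpha\in[4^{-j},2\cdot4^{-j}]\times[-16^{-j},16^{-j}]$$
and with no three consecutive points collinear. The line through $v_j^0$ and $v_{j+1}^0$ has an equation $\nu_2=b_j\nu_1+m_j$, where $b_j,m_j\in\Q$, $b_j=O(4^{-j})$ and $b_j\ne b_{j+1}$. Let $q_j$ be a common denominator of $b_j$ and $m_j$, and set
$$k_j:=q_j(-b_j,1,-m_j)\in\Z^3\,,\qquad L_j:=\{\nu_2=b_j\nu_1+m_j+\varepsilon_j\}\,.$$
The numbers $\varepsilon_j$ are taken linearly independent over $\Q$, and so small that the points $v_j:=L_{j-1}\cap L_j$ satisfy $v_j-\alpha=O(4^{-j})$. One more smallness condition will be imposed in Step 2.

For $j\ge2$ consider the intervals
$$J_j:=\Big[\frac1{2j+1},\frac1{2j}\Big]\,,\qquad I_j:=\Big[\frac1{2j+2},\frac1{2j+1}\Big]\,,\qquad\Sigma_j:=J_{j+1}\cup I_j\cup J_j\,.$$
Their lengths are of order $j^{-2}$, and $\Sigma_i\cap\Sigma_j=\emptyset$ for $|i-j|\ge2$. Define $b:[0,\frac14]\to\R$ and $\Gamma:[0,\frac14]\to\R^2$, vanishing at $0$, as follows.
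\begin{itemize}
\item On $I_j$: $b=b_j$, and $\alpha+\Gamma$ moves along $L_j$ from $v_{j+1}$ to $v_j$.
\item On $J_j$: $\alpha+\Gamma=v_j$, and $b$ moves from $b_j$ to $b_{j-1}$.
\end{itemize}
Each motion is a rescaled copy of one smooth step function, constant near its endpoints. The $m$-th derivatives on $\Sigma_j$ are $O(4^{-j}j^{2m})$, so $b$ and $\Gamma$ are $C^\infty$ and flat at $0$. Moreover,
\begin{equation}\label{poly}
\Gamma_2'=b\,\Gamma_1'\,,\qquad\alpha+\Gamma(s)\in L_j\quad\text{for }s\in\Sigma_j\,.
\end{equation}

For $|y|\le4$ and small $x,\mu$, the equation
\begin{equation}\label{foot}
x=X-y\,b(X^2+\mu)
\end{equation}
has a unique small solution $X$. It is smooth, since the $X$--derivative of the right--hand side lies in $[\frac12,2]$. Put
$$s:=X^2+\mu\,,\qquad G(x,y,\mu):=\int_0^X\Gamma_1(t^2+\mu)\,dt+y\,(\Gamma_2-b\,\Gamma_1)(s)\,.$$
Then $s=0$ if and only if $x=\mu=0$, and $G$ is flat on this set. By (\ref{poly}), $d(\Gamma_2-b\Gamma_1)=-\Gamma_1\,db$. Hence, at fixed $\mu$,
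$$dG=\Gamma_1\,(dX-y\,db-b\,dy)+\Gamma_2\,dy=\Gamma_1(s)\,dx+\Gamma_2(s)\,dy\,.$$
The integrable Hamiltonian $\mathcal K:=z+\alpha\cdot(x,y)+G$ thus has frequency $(\alpha+\Gamma(s),1)$, and
\begin{equation}\label{res}
k_j\cdot\nabla\mathcal K=q_j\varepsilon_j\qquad\text{wherever }s\in\Sigma_j\,.
\end{equation}

\subsection{Step 2: Conjugations}

Let $s_j:=(x+b_jy)^2+\mu$. This function is constant in the direction $k_j$. We claim that
\begin{equation}\label{close}
|s-s_j|\le C4^{-j}\qquad\text{if }s\in\Sigma_j\ \text{ or }\ s_j\in\Sigma_j\,.
\end{equation}
In the first case, $X-(x+b_jy)=y(b(s)-b_j)=O(4^{-j})$. In the second case, $x+b_jy$ solves (\ref{foot}) up to an error $O(4^{-j})$, so it is again within $O(4^{-j})$ of $X$. This proves the claim.

Choose smooth functions $\chi_j:\R\to[0,1]$ supported in $\Sigma_j$, at distance at least $\kappa j^{-2}$ from its endpoints. We require that the sets $\{\chi_j=1\}$ be intervals, and that consecutive ones overlap on a length at least $\kappa j^{-2}$. Put $f_j:=\chi_j(s_j)$. Since $4^{-j}\ll j^{-2}$, it follows from (\ref{close}) that, for $j_0$ large:
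\begin{itemize}
\item[(1)] for $j\ge j_0$, on the support of $f_j$ the value $s$ lies in $\Sigma_j$, at distance at least $\kappa j^{-2}/2$ from its endpoints;
\item[(2)] wherever $s$ is positive and small, $f_j=1$ for some $j\ge j_0$.
\end{itemize}
From now on $j\ge j_0$.

Let $U_j$ be the time--one map of the Hamiltonian $-q_j^{-1}f_j\sin(k_j\cdot\theta)$. Both $x+b_jy$ and $k_j\cdot\theta$ are constant along its flow, so
\begin{equation}\label{U}
U_j^{\pm1}(\theta,r)=\Big(\theta\mp q_j^{-1}\sin(k_j\cdot\theta)\nabla f_j\,,\ \ r\pm q_j^{-1}f_j\cos(k_j\cdot\theta)\,k_j\Big)\,.
\end{equation}
This map changes $y$ by at most $1$, and it changes $s$ by $O(4^{-j})$ in view of (\ref{close}). By (1) and (\ref{res}), for $|y|\le3$,
$$\mathcal K\circ U_j=\mathcal K+\varepsilon_jP_j\,,\qquad P_j:=f_j\cos(k_j\cdot\theta)\,.$$

The maps $U_j$ with $j$ odd have disjoint supports, which form a locally finite family in $\{s>0\}$. Together they define a symplectic map $U^{\rm o}$ there. Define $U^{\rm e}$ in the same way from the even indices. For $s>0$ and $|y|\le2$, set
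\begin{equation}\label{Kp}
\mathcal K':=\mathcal K\circ U^{\rm o}\circ U^{\rm e}=\mathcal K+\sum_{j\ \rm even}\varepsilon_jP_j+\sum_{j\ \rm odd}\varepsilon_j\,P_j\circ U^{\rm e}\,.
\end{equation}
The functions $P_j$ and $P_j\circ U^{\rm e}$ are smooth in all variables, including $\mu$. They vanish near $\{s=0\}$, and they do not depend on the $\varepsilon_i$. We take $\varepsilon_j$ so small that the $j$-th term in (\ref{Kp}) has $C^j$ norm at most $2^{-j}$. Then
$$\mathcal K'=z+\alpha\cdot(x,y)+R(\theta,x,y,\mu)\,,$$
where $R$ extends to a $C^\infty$ function which is flat on $\{x=\mu=0\}$.

\begin{lem}\label{escape}
If $s_0>0$ is small, no half--orbit of $\mathcal K'$ stays in $\{0<s<s_0,\ |y|<1/2\}$.
\end{lem}

\begin{proof}
Suppose that one does. Its image under $U^{\rm o}\circ U^{\rm e}$ is a half--orbit of $\mathcal K$. That orbit has constant actions $r^0=(x^0,y^0,z^0)$, and its angles $\Theta(t)$ move linearly.

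The value $s(r^0)$ belongs to $\Sigma_j$ for at most one odd index $i$ and at most one even index $l$. By (1), and because $U_i$ changes $s$ by $O(4^{-i})$, the original orbit is $U_l^{-1}U_i^{-1}(\Theta(t),r^0)$. If one of the two indices is absent, the corresponding map and terms are omitted.

Put $\Phi_i:=k_i\cdot\Theta$ and $\Phi_l:=k_l\cdot\Theta$. By (\ref{U}), along the original orbit
$$y=y^0-f_i(r^0)\cos\Phi_i-f_l(r^1)\cos(\Phi_l+A\sin\Phi_i)\,,$$
where $A$ is a constant and $r^1:=r^0-q_i^{-1}f_i(r^0)\cos\Phi_i\;k_i$. By (\ref{res}), $\Phi_i$ and $\Phi_l$ have the rationally independent frequencies $q_i\varepsilon_i$ and $q_l\varepsilon_l$. So the pair $(\Phi_i,\Phi_l)$ is dense in $\T^2$ along the half--orbit.

By (2), one of $f_i(r^0)$ and $f_l(r^0)$ equals $1$.
\begin{itemize}
\item If $f_i(r^0)=1$, take $\Phi_i\in\{0,\pi\}$ and $\Phi_l=\pi/2$.
\item If $f_l(r^0)=1$, take $\Phi_i=\pi/2$, so that $r^1=r^0$, and $\Phi_l+A\in\{0,\pi\}$.
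\end{itemize}
In either case the formula for $y$ gives the two values $y^0\pm1$. Thus $y$ comes arbitrarily close to both of them, which contradicts $|y|<1/2$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{example}}

We return to $d$ degrees of freedom. Near $\T^d\times\{0\}$, define $H(\theta,r)$ by the implicit function theorem as the small solution of
$$H=\omega\cdot r+R\big(\theta,x,y,|u|^2+H^2\big)\,.$$
Let $\ell:=\{x=0,\ u=0,\ \omega\cdot r=0\}$, which is a line. Near $\T^d\times\{0\}$, the set $\{x=0,\ u=0,\ H=0\}$ coincides with $\T^d\times\ell$. Property (i) follows from the flatness of $R$. In particular, $\T^d\times\ell$ is invariant.

The function $H$ does not depend on the angles conjugate to $u$. Hence $\mu:=|u|^2+H^2$ is an integral. On a level $\{H=E\}$, the differential of $H$ is a multiple, by a factor close to $1$, of the differential of
$$\omega\cdot r+R\big(\theta,x,y,|u|^2+E^2\big)\,,$$
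in which $E$ is held fixed. Therefore, up to a time change with bounded ratio, the variables $(\theta_1,\theta_2,\theta_d,x,y,z)$ follow the flow of $\mathcal K'$ with parameter $\mu$.

Choose $\mathcal U$ so small that $s<s_0$ and $|y|<1/2$ on it. Outside $\T^d\times\ell$ we have $s>0$, and Lemma~\ref{escape} gives (ii). \hfill$\blacksquare$

\begin{oss}
In the examples of \cite{EFK}, the role of $s$ is played by one of the actions. Its level sets are parallel hyperplanes, and one of them survives. Here the frequencies $\alpha+\Gamma(s)$ are constant along lines whose direction $(-b,1)$ turns slowly. These lines converge to $\ell$, just as the approximate rulings of Lemma~\ref{ruling} converge to the segment in Theorem~\ref{grad}.
\end{oss}

\end{document}
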